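# Wetting and layering for Solid-on-Solid at all temperatures: the critical line, the non-universal exponent, and layering up to the roughening point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Solid-on-Solid surface on $\mathbb Z^2$ above a hard wall that gives a reward $h$ to each contact. Its wetting point and critical behavior have been known only at low temperature. We determine them for every inverse temperature $\beta>0$.

(A) The wetting point is $h_w(\beta)=\log\frac{e^{4\beta}}{e^{4\beta}-1}$, in the rough phase as well as in the smooth one.

(B) The excess free energy at $h_w(\beta)+u$ is $u^{\kappa+o(1)}$, where $\kappa=12/(4-3\omega)$ if $\omega\le 8/9$ and $\kappa=2/(\sqrt2-\sqrt\omega)^2$ otherwise. Here $\omega(\beta)\le 6/\pi$ is the capillary parameter of the free surface, which is positive exactly in the rough phase. This is the non-universal critical wetting predicted by renormalization group theory.

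(C) At every temperature below the roughening temperature, infinitely many first order transitions accumulate at $h_w(\beta)$.

## 1. Introduction

An interface above an attractive wall gains energy by touching the wall and entropy by moving away. The point at which it detaches is the *wetting transition*. For three dimensional systems with short range forces, two pictures have been predicted, separated by the roughening temperature of the free interface.

Below that temperature the interface should leave the wall through infinitely many first order *layering transitions* [PSW]. Above it, the renormalization group analyses of Brézin, Halperin and Leibler [BHL], Lipowsky, Kroll and Zia [LKZ], and Fisher and Huse [FH] predict a continuous transition whose exponents depend on a *capillary parameter* $\omega$. When $\omega<2$ the critical point should be unaffected by large scale fluctuations. When $\omega>2$ it should move, and the singularity should become essential. The mathematical literature is surveyed in [IV].

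The Solid-on-Solid (SOS) model is known to have both a smooth and a rough phase, so both pictures can be tested on it. Chalker [Ch] proved that for all $\beta$
$$\log\frac{e^{4\beta}}{e^{4\beta}-1}\le h_w(\beta)\le\log\frac{16(e^\beta+1)}{e^\beta-1}.$$
Alexander, Dunlop and Miracle-Solé [ADM] constructed the first layered phases. Lacoin [L1, L2] then solved the problem at low temperature: Chalker's lower bound is exact, the free energy has critical exponent $3$, and there are infinitely many layering transitions. Later works describe the height of the surface for $h\le h_w$ [FY, CGL] and the effect of disorder [Cho]. Apart from Chalker's bounds, all these results require low temperature. Three questions remain.

- (A) Where is the wetting line outside the Peierls regime, and in particular in the rough phase?
- (B) Does the rough surface have the predicted non-universal exponent?
- (C) Does the infinite sequence of layering transitions persist up to the roughening temperature?

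We answer all three. The proofs use correlation inequalities and reflection positivity in place of expansions. To our knowledge, the answer to (B) is the first proof of these non-universal exponents for a lattice interface.

## 2. Model and results

### 2.1. The Solid-on-Solid model and its roughness

Let $\Lambda_r=[-r,r]^2\cap\mathbb Z^2$. The edge $e=(x,i)$ joins $x$ to $x+e_i$, and $\nabla\phi(e)=\phi(x+e_i)-\phi(x)$. For a finite set $\Lambda$ and a boundary condition $\psi$, the measure $\mathbf P^\psi_\Lambda$ gives weight $e^{-\beta\mathcal H(\phi)}$ to each $\phi:\mathbb Z^2\to\mathbb Z$ that equals $\psi$ outside $\Lambda$. Here $\mathcal H(\phi)=\sum_e|\nabla\phi(e)|$, summed over the edges that meet $\Lambda$. We omit $\psi$ when $\psi\equiv0$. In that case the partition function is $\mathcal Z_\Lambda$, and we set $\mathrm f(\beta)=\lim_N|\Lambda_N|^{-1}\log\mathcal Z_{\Lambda_N}$.

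**Theorem A** ([BW, FS, La]). *There is $\beta_R\in(0,\infty)$ such that $\mathrm{Var}_{\Lambda_L}\phi(0)$ is bounded in $L$ if $\beta>\beta_R$, and is at least $c\log L$ for large $L$ if $\beta\le\beta_R$.*

The dichotomy and the behavior at $\beta_R$ are due to Lammers [La]. Monotonicity in $\beta$ is recalled in Appendix A.1.

With free boundary conditions, the law of $\nabla\phi$ converges to a translation invariant measure $\mathbf P_\infty$ (see Section 3.3). The next statement defines the parameter that governs the critical behavior.

**Proposition 2.1.** *For every $\beta>0$ there is $\sigma=\sigma(\beta)\ge0$ such that*
$$\mathrm{Var}_\infty\big(\phi(x)-\phi(0)\big)=(2\sigma+o(1))\log|x|\qquad\text{as }|x|\to\infty .$$
*It vanishes if and only if $\beta>\beta_R$, and*
$$\omega(\beta):=8\beta^2\sigma(\beta)\le\frac6\pi<2. \tag{2.1}$$

### 2.2. The wetting problem

For a constant boundary condition $n\ge0$ and $h\in\mathbb R$, let $\mathbf P^{n,h}_\Lambda$ be the measure with partition function
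$$\mathcal Z^{n,h}_\Lambda=\sum_{\phi\ge0}e^{-\beta\mathcal H(\phi)+h\,\#\{x\in\Lambda:\ \phi(x)=0\}} .$$
The free energy $\mathrm f(\beta,h)=\lim_N|\Lambda_N|^{-1}\log\mathcal Z^{n,h}_{\Lambda_N}$ is convex in $h$ and independent of $n$. Its derivative, where it exists, is the asymptotic contact fraction. Set
$$h_w(\beta)=\sup\{h:\mathrm f(\beta,h)=\mathrm f(\beta)\},\qquad h_0=\log\frac{e^{4\beta}}{e^{4\beta}-1},\qquad F(u)=\mathrm f(\beta,h_0+u)-\mathrm f(\beta).$$

**Theorem B** ([L1, L2]). *If $\beta$ is sufficiently large, then $h_w(\beta)=h_0$, $F(u)\asymp u^3$ as $u\downarrow0$, and $F$ fails to be differentiable along a sequence decreasing to $0$.*

### 2.3. Main results

**Theorem 2.2.** *For every $\beta>0$,*
$$h_w(\beta)=\log\frac{e^{4\beta}}{e^{4\beta}-1}.$$

**Theorem 2.3.** *For every $\beta>0$, with $\omega=\omega(\beta)$,*
$$\lim_{u\downarrow0}\frac{\log F(u)}{\log u}=\kappa:=\begin{cases}\dfrac{12}{4-3\omega}&\text{if }\omega\le 8/9,\\[2ex] \dfrac{2}{(\sqrt2-\sqrt\omega)^2}&\text{if }\omega\ge8/9.\end{cases}$$
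*In particular, the wetting transition is continuous and of finite order at all temperatures. The exponent equals $3$ for all $\beta>\beta_R$ and is strictly larger for all $\beta\le\beta_R$.*

**Theorem 2.4.** *For every $\beta>\beta_R$ there is a sequence $u_n\downarrow0$ such that $\partial^-F(u_n)<\partial^+F(u_n)$ for every $n$.*

**Remark 2.5.** The predictions of [BHL, LKZ, FH] concern a Gaussian interface of stiffness $K$ in a potential $-ue^{-\phi/\xi}+e^{-2\phi/\xi}$, with $\omega=1/(4\pi K\xi^2)$. Definition (2.1) corresponds to $K=1/(2\pi\sigma)$ and $\xi=1/(4\beta)$. For SOS the repulsion decays like $e^{-3\phi/(2\xi)}$. This changes the first branch of $\kappa$ and moves the crossover from $1/2$ to $8/9$. The second branch is exactly theirs. Their third regime is excluded by (2.1), and thus by the inequality $\pi>3$.

**Remark 2.6.** We do not compute $\sigma(\beta)$ in the rough phase, so we do not decide which branch applies at a given rough temperature. We also do not locate the points $u_n$, nor prove that layering is absent for $\beta\le\beta_R$.

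### 2.4. Organization of the proof

Section 3 collects the tools, two of which are proved in Appendix A. Section 4 reduces Theorems 2.2 and 2.3 to four propositions. Section 5 studies the surface without a wall, and Section 6 proves the bounds on the free energy. Theorem 2.4 is proved in Section 7.

Constants $c,C$ may depend on $\beta$ and on parameters that have been fixed. The scales $r,R,L,N$ are powers of two, and $N$ is always sent to infinity first.

## 3. Technical preliminaries

### 3.1. Removing the wall

For a finite set $A\subset\mathbb Z^2$, or a proper subset of a torus, let $\mathcal N(A)$ be the number of edges with both ends in $A$. Set $\bar H(A)=\log\mathcal Z^{0,0}_A-h_0|A|$. The following representation is from [L1, Section 3].

**Lemma 3.1.** *Let $\psi\ge0$ have zero set $A$, and let $h=h_0+u$. Then*
$$e^{-\beta\mathcal H(\psi)+h|A|}=\sum_{\phi:\ \max(\phi,0)=\psi}e^{-\beta\mathcal H(\phi)+u|A|-\bar H(A)} .$$
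*Moreover $c_1\mathcal N(A)\le\bar H(A)\le c_2\mathcal N(A)$ for some $c_1,c_2>0$.*

*Proof.* The identity follows from $|\nabla\phi|=|\nabla\phi_+|+|\nabla\phi_-|$ by summing over $\phi_-$. Next,
$$e^{\bar H(A)}=\mathbf E\exp\Big(2\beta\sum_{\{x\sim y\}\subset A}\min(\zeta_x,\zeta_y)\Big),$$
where the $\zeta_x$ are independent and $\mathbf P(\zeta_x\ge k)=e^{-4\beta k}$. Jensen's inequality gives the lower bound. For the upper bound, $\bar H$ is additive over connected components and vanishes on singletons. It is at most $C|A|$, as one sees by keeping only a spanning forest in $\mathcal H$. ∎

From now on $A=\{x:\phi(x)\le0\}$, so that
$$\mathcal Z^{n,h_0+u}_\Lambda=\mathcal Z_\Lambda\,\mathbf E^n_\Lambda\big[e^{u|A|-\bar H(A)}\big].\tag{3.1}$$

### 3.2. Monotonicity

On any finite graph, and with any one-site weights, SOS measures satisfy the FKG inequality and increase stochastically with the boundary condition. Without one-site weights, boundary conditions $\psi\le\psi'\le\psi+1$ admit a coupling with
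$$\phi\le\phi'\le\phi+1.\tag{3.2}$$
Indeed, heat bath dynamics driven by the same uniform variables preserve both inequalities.

For $k\in\mathbb Z$, let $\mathcal B_r(k)$ be the event that no nearest neighbor path in $\{\phi>k\}$ joins $\Lambda_r$ to $\Lambda_{2r-1}^c$. Reveal $\phi$ outside $\Lambda_{2r-1}$, then on the components of $\{\phi>k\}$ that meet this region, and on their neighbors. The unrevealed set $\Omega$ has boundary values at most $k$. We obtain the following.

**Exploration principle.** *The event $\mathcal B_r(k)$ is determined by the revealed values. When it occurs, $\Lambda_{r-1}\subset\Omega\subset\Lambda_{2r}$, and the conditional law of $\phi-k$ in $\Omega$ is stochastically dominated by $\mathbf P_\Omega$.*

### 3.3. Linear constraints

Let $E$ be a finite set and $U\subset\mathbb R^E$ a linear subspace. Let $\mathbf P_U$ be the probability on $U\cap\mathbb Z^E$ with weights $e^{-\beta\|\eta\|_1}$. For $\|j\|_\infty<\beta$ set $\Psi_U(j)=\log\mathbf E_Ue^{\langle j,\eta\rangle}$. With zero, free or periodic boundary conditions, the law of $\eta=\nabla\phi$ has this form.

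**Lemma 3.2.**

(i) *If $U\subset U'$ then $\Psi_U\le\Psi_{U'}$, and hence $\mathrm{Var}_U\langle j,\eta\rangle\le\mathrm{Var}_{U'}\langle j,\eta\rangle$. In particular $\mathrm{Var}_U\langle j,\eta\rangle\le C\|j\|_2^2$, and $\Psi_U(j)\le C_{\beta'}\|j\|_2^2$ when $\|j\|_\infty\le\beta'<\beta$.*

(ii) *$\Psi_U(j)\ge\frac12\mathrm{Var}_U\langle j,\eta\rangle$.*

(iii) *A translate of a sublattice of $\mathbb Z^E$ has no more total weight than the sublattice itself. Hence, if $Y$ is a vector of integer valued linear forms, $-\log\mathbf P_U(Y=0)$ is at most the Shannon entropy of $Y$.*

(iv) *If $E=E_1\sqcup E_2$, then $\sum_{i=1,2}\mathrm{Var}_U\langle\mathbf 1_{E_i},\eta\rangle\le(|E|+\dim U)/\beta^2$.*

The lemma rests on an inequality of Regev and Stephens-Davidowitz [RS], which was brought to height functions by Aizenman, Harel, Peled and Shapiro [AHPS]. The proof is in Appendix A.1.

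For a finite set $E$ of edges of $\mathbb Z^2$, the *free measure* $\mathbf P^E$ is $\mathbf P_{U(E)}$, where $U(E)$ is the space of restrictions of gradients to $E$. We have $U(E\sqcup E')\subset U(E)\oplus U(E')$. By (i), Laplace transforms decrease as $E$ grows. The limit $\mathbf P_\infty$ therefore exists, does not depend on the exhaustion, and satisfies (ii).

### 3.4. The torus and the chessboard estimate

Let $\mathbb T=(\mathbb Z/N\mathbb Z)^2$ and $M=\lfloor\sqrt N\rfloor$. Let $\mathbf P_{\mathbb T}$ be the SOS measure on $\mathbb T$ modulo constants, and $\mathcal Z_{\mathbb T}$ its partition function. Let $\mu_h$ be the wetting measure on $\{0,\dots,M\}^{\mathbb T}$, and $\mathcal Z^h_{\mathbb T}$ its partition function. Then
$$N^{-2}\log\mathcal Z_{\mathbb T}\to\mathrm f(\beta),\qquad N^{-2}\log\mathcal Z^h_{\mathbb T}\to\mathrm f(\beta,h).\tag{3.3}$$
For the lower bounds, make $\phi$ constant on a grid of fixed large mesh. For the upper bounds, fix $\phi$ on the two axes. There are $e^{o(N^2)}$ choices, and replacing these values by $0$ changes the energy by $o(N^2)$. For $\mathcal Z_{\mathbb T}$ one first sets $\phi(0)=0$ and restricts to $\sum_{\rm axes}|\phi|\le N^{7/4}$. This event has probability tending to one, since $\mathrm{Var}\,\phi(x)\le CN$.

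All measures on $\mathbb T$ to which we apply the next result have translation invariant, symmetric, nearest neighbor interactions. They are therefore reflection positive with respect to lattice lines. Let $D$ be a rectangle whose side lengths divide $N/2$. Reflections in its sides tile $\mathbb T$ with $m$ blocks, and carry a function $f$ of the field in $D$ to functions $\vartheta_tf$, $1\le t\le m$.

**Theorem C** ([FILS], [Bi, Section 5]). *For $f\ge0$ let $z_\mu(f)=\mu[\prod_t\vartheta_tf]^{1/m}$. Then $\mu[\prod_{t\in X}\vartheta_tf]\le z_\mu(f)^{|X|}$ for every set $X$ of blocks. For events, $z_\mu(\mathcal E\cup\mathcal E')\le z_\mu(\mathcal E)+z_\mu(\mathcal E')$.*

We write $\mathrm{Ent}$ for relative entropy. We shall often use the entropy inequality $\nu[Y]\le\mathrm{Ent}(\nu|\mathbf P)+\log\mathbf E e^Y$.

### 3.5. Exponential moments

The next proposition says that the same coefficient governs free squares and the infinite volume measure. It is proved in Section 5.1. Let $E_n=\{0,\dots,n-1\}^2\times\{1,2\}$.

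**Proposition 3.3.** *There are $\sigma\in[0,\frac3{4\pi\beta^2}]$ and $S:[-\pi,\pi]^2\setminus\{0\}\to\mathbb R_+$ with the following properties.*

(i) *For $v\in\mathbb R^2$, $\ n^{-2}\,\mathrm{Var}^{E_n}\big(\sum_{(x,i)\in E_n}v_i\eta(x,i)\big)\to2\pi\sigma|v|^2$.*

(ii) *The function $|k|^2S(k)$ is bounded and tends to $2\pi\sigma$ as $k\to0$. For finitely supported $f$ with zero sum,*
$$\mathrm{Var}_\infty\langle f,\phi\rangle=\frac1{(2\pi)^2}\int S(k)|\hat f(k)|^2dk .$$

Part (i) gives sharp upper bounds for slowly varying test functions. Set
$$\mathcal R(j)=\sum_e j(e)^4+\sum_e\sum_{i=1,2}\big(j(e+e_i)-j(e)\big)^2 .$$

**Lemma 3.4.** *Fix $\varepsilon>0$ and $\beta'<\beta$, and let $N$ be large. Let $U$ be a space of functions on the edges of $\mathbb T$ whose circulation vanishes around every plaquette outside a given set of $m$ plaquettes. If $\|j\|_\infty\le\beta'$, then*
$$\Psi_U(j)\le(\pi\sigma+\varepsilon)\|j\|_2^2+C\,(\mathcal R(j)+m).$$
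*The same bound, with $m=0$, holds under $\mathbf P_\infty$.*

*Proof.* Fix a large dyadic $n$ and partition the edges into translates of $E_n$. By Lemma 3.2(i), $\Psi_U(j)$ is at most a sum over these blocks. On a block containing an exceptional plaquette we drop all constraints, and its contribution is at most $C$. On the other blocks we use the free measure. Its log-Laplace transform is smooth and even, hence at most $\frac12\mathrm{Var}\langle j,\eta\rangle+C\sum j^4$.

On such a block write $j=\bar j+(j-\bar j)$, where $\bar j$ is obtained by averaging in each of the two edge directions. Proposition 3.3(i) bounds the variance of the first part. The variance of the second part is at most $C\|j-\bar j\|_2^2$, and the Poincaré inequality bounds this by the block's contribution to $C\mathcal R(j)$. Conclude with $(s+t)^2\le(1+\varepsilon')s^2+C_{\varepsilon'}t^2$. ∎

The lemma applies to zero boundary conditions, by embedding the domain in a large torus. Let $\ell_r(x)$ be the average of $\phi$ over $x+\Lambda_r$.

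**Lemma 3.5.** *Fix $\varepsilon>0$, and let $L$ be large and $y\in\Lambda_{8L}$. Let $X$ be one of*
$$\ell_r(0)\quad(1\le r\le L),\qquad \phi(0),\qquad\tfrac12(\phi(0)+\phi(e_i)),$$
*and put $r=1$ in the last two cases. Then $X-\ell_L(y)=\langle j,\nabla\phi\rangle$ for some $j$ supported in $\Lambda_{10L}$ with*
$$\|j\|_2^2\le\frac1{2\pi}\log\frac Lr+C,\qquad\mathcal R(j)\le C,$$
*and with $\|j\|_\infty$ at most $C/r$, $\frac14+\varepsilon$ and $\frac16+\varepsilon$ respectively.*

The construction is in Appendix A.2.

**Corollary 3.6.** *Fix $\theta$. In the three cases of Lemma 3.5, assume respectively that $r\to\infty$, that $|\theta|<4\beta$, and that $|\theta|<6\beta$. Then, uniformly over spaces $U$ of gradients,*
$$\log\mathbf E_U\,e^{\theta(X-\ell_L(y))}\le\frac{\sigma\theta^2}2\log\frac Lr+o(\log L).$$
*Under $\mathbf P_\infty$ this holds with equality.*

*Proof.* The upper bound combines the last two lemmas. For the lower bound, write $X-\ell_L(y)=\langle f,\phi\rangle$. We have $|\hat f(k)|\ge1-C/K$ when $K/L\le|k|\le1/(Kr)$. Apply Lemma 3.2(ii) and Proposition 3.3(ii), and let $K\to\infty$. ∎

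## 4. Organization of the proof of Theorems 2.2 and 2.3

By (3.1), an isolated contact earns $u$ and two adjacent contacts pay a constant. The following heuristic guides the proof. Keeping the surface near height $b\log L$ on scale $L$ costs about $L^{-2}$ per site. Corollary 3.6 suggests that single and double contacts then have densities $L^{-I_{4\beta}(b)}$ and $L^{-I_{6\beta}(b)}$, where
$$I_\theta(b)=\max_{0\le t\le\theta}\big(tb-\sigma t^2/2\big).$$
The surface should therefore come down to the level $b_*$ defined by $I_{6\beta}(b_*)=2$.

We now fix notation. Since $I_{6\beta}(4\beta\sigma)=\omega<2$, we have $b_*>4\beta\sigma$. Hence
$$I:=I_{4\beta}(b_*)=4\beta b_*-\omega>0 .$$
If $\omega\le8/9$, then $6\beta b_*=2+9\omega/4$ and $2-I=2/3-\omega/2$. Otherwise $b_*=2\sqrt\sigma$ and $2-I=(\sqrt2-\sqrt\omega)^2$. In both cases
$$I<2\qquad\text{and}\qquad\kappa=\frac2{2-I}.\tag{4.1}$$

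The first step is to show that zero boundary conditions do not lower the coefficient $\sigma$.

**Proposition 4.1.** *Let $L\to\infty$. Let either $X=\ell_r(0)$ with $r\to\infty$, $r\le L/8$ and $\theta\in\mathbb R$, or $X=\phi(0)$ with $r=1$ and $|\theta|<4\beta$. Uniformly over $\Lambda_{L/2}\subset\Omega\subset\Lambda_{2L}$,*
$$\log\mathbf E_\Omega\,e^{\theta X}=\frac{\sigma\theta^2}2\log\frac Lr+o(\log L).$$

This gives a lower bound on the free energy.

**Proposition 4.2.** *We have $F\ge0$ on $\mathbb R$. For $u>0$,*
$$F(u)\ge uL^{-I-o(1)}-L^{-2+o(1)},$$
*where the terms $o(1)$ tend to zero as $L\to\infty$ and do not depend on $u$.*

For the upper bound we must show that no strategy brings the surface lower. Let $\mathbf P^\circ$ be the law of $\phi:\mathbb T\to\mathbb Z$ when $\nabla\phi$ has law $\mathbf P_{\mathbb T}$ and $\phi(0)$ is independent and uniform on $\{-M,\dots,M\}$.

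**Proposition 4.3.** *Fix $b\in(0,b_*)$ and $\delta\in(0,1)$. Let $r$, and then $N$, be large. Suppose that a translation invariant probability $\nu$ satisfies*
$$\mathrm{Ent}(\nu|\mathbf P^\circ)\le r^{-2-\delta}N^2\qquad\text{and}\qquad\nu(\ell_r(0)\le b\log r)\ge10^{-3}.$$
*Then $\nu(\phi(0)\le0,\ \phi(e_1)\le0)\ge r^{-2}$.*

We apply this to a nearest neighbor version of (3.1). Set
$$\tilde Z(u)=\mathbf E^\circ\big[e^{u|A|-c_1\mathcal N(A)};\ \|\phi\|_\infty\le M\big],\qquad G(u)=\limsup_NN^{-2}\log\tilde Z(u).$$

**Proposition 4.4.** *For $u>0$ we have $F(u)\le G(u)\le u$. For every $\varepsilon\in(0,I/2)$ there is $q\ge2$ such that $G(u)\le u\,G(qu)^{I/2-\varepsilon}$ for all small $u>0$.*

*Proof of Proposition 2.1.* The variance asymptotics and (2.1) follow from Proposition 3.3.

If $\sigma=0$, Proposition 4.1 and Lemma 3.2(ii) give $\mathrm{Var}_{\Lambda_L}\phi(0)=o(\log L)$. Thus $\beta>\beta_R$ by Theorem A.

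Conversely, let $\beta>\beta_R$. The law of $\phi(0)$ under $\mathbf P_{\Lambda_L}$ is symmetric and log-concave [Sh, Section 8.2], and its variance is bounded. Hence $\mathbf E_{\Lambda_L}e^{\theta\phi(0)}$ is bounded for some $\theta>0$. Proposition 4.1 then forces $\sigma=0$. ∎

*Proof of Theorems 2.2 and 2.3.* For $u\le0$, (3.1) gives $F(u)\le0$, and so $F(u)=0$. For small $u>0$, take $L\asymp u^{-1/(2-I-\varepsilon)}$ in Proposition 4.2 and then let $\varepsilon\to0$. By (4.1) this gives $F(u)\ge u^{\kappa+o(1)}>0$, which proves Theorem 2.2.

Let $\tilde\kappa=\liminf_{u\downarrow0}\log G(u)/\log u$. It lies in $[1,\kappa]$. Proposition 4.4 gives $\tilde\kappa\ge1+\tilde\kappa I/2$, that is, $\tilde\kappa\ge\kappa$. Therefore $F(u)\le u^{\kappa-o(1)}$. ∎

## 5. The surface without a wall: proof of Propositions 3.3 and 4.1

The closest earlier result is the Gaussian scaling limit of the discrete Gaussian model throughout its rough phase [O]. Spectral representations serve a related purpose for the six-vertex model in [DKLM]. The joint use of axis and diagonal transfer matrices is familiar from the Ising model [AD], and subadditive free boundary quantities are standard in homogenization [AKM].

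### 5.1. Proof of Proposition 3.3

*Step 1: a subadditive limit.* For $k\in[-\pi,\pi]^2$ and $v\in\mathbb C^2$, let
$$V_E(k,v)=\mathbf E^E\Big|\sum_{(x,i)\in E}e^{\mathrm ik\cdot x}v_i\,\eta(x,i)\Big|^2 .$$
This quantity is invariant under translations of $E$. By Lemma 3.2(i), it is subadditive under disjoint unions and at most $C|E||v|^2$.

Consider edge sets of rectangles, parallel to the axes or to the diagonals, whose two side lengths tend to infinity. Any much larger rectangle can be packed with translates of a given large one, leaving a small proportion of edges uncovered. Therefore
$$T(k,v)=\lim\frac{2V_E(k,v)}{|E|}$$
exists and does not depend on the sequence of rectangles. Moreover $T\le n^{-2}V_{E_n}$ for every $n$.

By the lattice symmetries, $T(0,v)=a|v|^2$ for some $a\ge0$. We set $\sigma=a/(2\pi)$, so that (i) holds. Since $\dim U(E)\sim|E|/2$, Lemma 3.2(iv) gives $2a\le3/\beta^2$. This is the claimed bound on $\sigma$.

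Let $d_i=1-e^{-\mathrm ik_i}$ and $z_i=|d_i|^2=2-2\cos k_i$. The circulation of $\eta$ around each plaquette is zero. Multiply this relation by $e^{\mathrm ik\cdot x}$ and sum over plaquettes. For $v=(d_2,-d_1)$, this reduces the sum defining $V_E$ to boundary terms, so $T(k,v)=0$. As $T(k,\cdot)$ is a nonnegative Hermitian form, for $k\ne0$ it can be written
$$T(k,v)=S(k)\,|d_1v_1+d_2v_2|^2 .$$
The function $(z_1+z_2)S(k)=\max_{|v|=1}T(k,v)$ is bounded. Since $T\le n^{-2}V_{E_n}$ and $V_{E_n}$ is continuous in $k$,
$$\limsup_{k\to0}\,(z_1+z_2)S(k)\le a.\tag{5.1}$$

Write $\langle f,\phi\rangle=\langle j,\eta\rangle$ with $j$ finitely supported. Sum the $\mathbf P^{E_n}$-variances of all translates of $j$, restricted to $E_n$. By Parseval's identity the result is $(2\pi)^{-2}\int V_{E_n}(k,\hat j(k))\,dk$. Divide by $n^2$ and use dominated convergence. Since $|d_1\hat j_1+d_2\hat j_2|=|\hat f|$, we obtain the formula in (ii). It remains to prove the lower bound matching (5.1).

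*Step 2: horizontal layers.* Take a vertical strip of fixed width. Let $\xi_t$ be the vector of horizontal gradients in row $t$. The sequence $(\xi_t)$ is governed by a transfer kernel that is symmetric, strictly positive, and at most $Ce^{-c(|\xi|+|\xi'|)}$. By the Perron–Frobenius theorem it converges, as the strip gets longer, to a reversible Markov chain with a spectral gap. The effect of the two ends decays exponentially.

By the spectral theorem, the limit of $2V_E(k,e_1)/|E|$ along this strip has the form
$$\sum_lc_l\,\frac{1-\lambda_l^2}{(1-\lambda_l)^2+\lambda_lz_2},\qquad c_l\ge0,\quad|\lambda_l|<1,$$
where $c_l$ and $\lambda_l$ do not depend on $k_2$. This is a sum of reciprocals of positive affine functions of $z_2$, so its reciprocal is concave. Letting the width grow, we find that for $k_1\ne0$,
$$1/S(k_1,k_2)\ \text{ is a concave function of }z_2\in[0,4].\tag{5.2}$$

*Step 3: diagonal layers.* Take the strip $0\le x_1-x_2\le2n-1$, with layers $x_1+x_2=t$. Two consecutive layers span a zigzag path with $2n$ vertices. Reversing this path exchanges the two layers. List the vertices of even and odd layers in opposite orders, and let $\xi_t$ be the vector of height differences in layer $t$. The transfer kernel then has the same properties as in Step 2. Let $\Pi$ be the transition operator of the limiting chain.

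Let $X_t$ be the sum of $\eta$ over the edges from layer $t$ to layer $t+1$. The reversal shows that $(\xi_t,\xi_{t+1},X_t)$ and $(\xi_{t+1},\xi_t,-X_t)$ have the same law. Let $g$ be the centered solution of $(\Pi-1)g=\mathbf E[X_0\mid\xi_0=\cdot\,]$, and write
$$X_t=X'_t+g(\xi_{t+1})-g(\xi_t).$$
Then $\mathbf E[X'_t\mid\xi_t]=0$, and by the symmetry $\mathbf E[X'_t\mid\xi_{t+1}]=0$. By the Markov property, the $X'_t$ are orthogonal to each other and to all the $g(\xi_s)$.

The spectral density of $(X_t)$ at frequency $k_1$ is therefore $\mathrm{Var}X_0'$ plus $z_1$ times the spectral density of $(g(\xi_t))$. It is minimal at $k_1=0$. Letting $n\to\infty$ gives $T((k_1,k_1),(1,1))\ge T(0,(1,1))$, which reads
$$2z_1S(k_1,k_1)\ge a.\tag{5.3}$$

*Step 4: conclusion.* We may assume $a>0$ and, by symmetry, $z_2\le z_1$. Fix a small $k_1\neq0$, and let $s(\cdot)$ be the concave function in (5.2). By (5.1), $s(z)\ge(z_1+z)/(a+\varepsilon)$ on $[0,2z_1]$. By (5.3), $s(z_1)\le2z_1/a$. Hence
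$$s(z_2)\le2s(z_1)-s(2z_1-z_2)\le\frac{z_1+z_2}a+C\varepsilon z_1 .$$
Thus $(z_1+z_2)S(k)\to a$ as $k\to0$. ∎

### 5.2. Long paths stay close to the average height

Fix $\varepsilon>0$. Let $\Gamma_r$ be the event that a path in $\{\phi>\ell_r(0)+\varepsilon\log r\}$ joins $\Lambda_r$ to $\Lambda^c_{2r-1}$. Call an event *rare* if, for every $K$, all large $r$ and $N$, and every $X\subset32r\mathbb Z^2\cap\mathbb T$, its translates by $X$ all occur with $\mathbf P_{\mathbb T}$-probability at most $r^{-K|X|}$. A finite union of rare events is rare, by the pigeonhole principle.

**Lemma 5.1.** *The event $\Gamma_r$ is rare.*

*Proof.* Let $t=\frac\varepsilon2\log r$. By Appendix A.2, a difference of two box averages at scale $r$, at distance $O(r)$ from each other, equals $\langle j,\eta\rangle$ with $\|j\|_\infty\le C/r$ and $\|j\|_2\le C$. Take $m$ such differences whose supports have bounded overlap. By Lemma 3.2(i), for any fixed $\theta$ and large $r$,
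$$\mathbf P_{\mathbb T}(\text{all }m\text{ differences are at least }t)\le(C_\theta e^{-\theta t})^m.\tag{5.4}$$

Consider the block $D=[0,r]\times[-4r,4r]$. Let $\ell^\pm=\ell_{r/4}((r/2,\pm3r))$ and $k=\lceil\ell^++t\rceil$. Let $\mathcal C$ be the event that $\{\phi\ge k\}$ crosses $[0,r]\times[-2r,2r]$ from left to right. The event $\Gamma_r$ is contained in the union of four rotated and translated copies of $\mathcal C$ and four events covered by (5.4). By Theorem C, it suffices to show that $z(\mathcal C)$ decays faster than any power of $r$, where $z=z_{\mathbf P_{\mathbb T}}$.

By Lemma 3.2(i), the event that $|\eta(e)|>r$ for some edge of $D$ has $z\le Cr^2e^{-cr}$. Outside this event, specify the endpoints $y_0,y_1$ of a crossing and the two values $\phi(y_i)-k\in[0,9r^2]$. This gives at most $Cr^6$ events $\mathcal C'$.

Suppose that all $m$ reflected copies of one event $\mathcal C'$ occur. Horizontally adjacent blocks share an endpoint. Hence $k$ is constant along each row of blocks, and the crossings in that row form a circuit around the torus.

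Pair the rows so that the boxes defining $\ell^-$ face each other. Each pair contains a band, a translate of $\{-10r\le x_2\le2r\}$, which contains both circuits. Reveal $\phi$ outside the bands. This determines all the values $k$. In each band, let $k_0$ be the smaller of the two row values. Reveal the components of $\{\phi<k_0\}$ that enter the band from outside, together with their neighbors.

The circuits prevent this exploration from reaching the boxes that define $\ell^-$. The unrevealed set has boundary values at least $k_0$. By monotonicity, symmetry and FKG, with conditional probability at least $2^{-m}$, every $\ell^-$ is at least the value $k_0$ of its band. In that case $\ell^--\ell^+\ge t$ throughout one row of each pair. By (5.4),
$$2^{-m}z(\mathcal C')^m\le2^m(C_\theta e^{-\theta t})^{m/2}.$$
Since $\theta$ is arbitrary, this beats the factor $r^6$. ∎

Let $Y$ count the translates of $\Gamma_r$ by $32r\mathbb Z^2$ that occur. Expanding the product gives $\mathbf E_{\mathbb T}e^Y\le(1+2r^{-K})^{(N/32r)^2}$. Hence every translation invariant law $\nu$ of the gradients satisfies
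$$\nu(\Gamma_r)\le2r^{-K}+Cr^2N^{-2}\,\mathrm{Ent}(\nu|\mathbf P_{\mathbb T}).\tag{5.5}$$

### 5.3. Proof of Proposition 4.1

Let $\ell=\ell_L(4Le_1)$. This average vanishes under $\mathbf P_\Omega$, so the upper bound is Corollary 3.6.

For the lower bound we first transfer (5.5) to $\mathbf P_\infty$. Sample $\phi$ from the free measure on an $N\times N$ square, regard it as a function on $\mathbb T$, and translate it uniformly. The resulting law converges locally to $\mathbf P_\infty$. Its entropy relative to $\mathbf P_{\mathbb T}$ is at most the expected energy of the $2N$ added edges, which is $O(N^{3/2})$. Thus $\mathbf P_\infty(\Gamma_L)\le2L^{-K}$ for every $K$ and large $L$.

Let $k=\lceil\ell+2\varepsilon\log L\rceil$, which is determined by the field outside $\Lambda_{2L}$. If $\mathcal B_L(k)$ fails, then $\Gamma_L$ occurs or $\ell_L(0)-\ell>\varepsilon\log L$. Both events have $\mathbf P_\infty$-probability smaller than any power of $L$.

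We may assume $\theta>0$. By Hölder's inequality and Corollary 3.6, the complement of $\mathcal B_L(k)$ contributes $o(1)$ to $\mathbf E_\infty e^{\theta(X-\ell)}$. On $\mathcal B_L(k)$ we use the exploration principle and Lemma 3.2(i). This gives
$$\mathbf E_\infty e^{\theta(X-\ell)}\le e^\theta L^{2\theta\varepsilon}\,\mathbf E_{\Lambda_{2L}}e^{\theta X}+o(1).$$
Corollary 3.6 evaluates the left side, and $\varepsilon$ is arbitrary. This proves the lower bound for $\Omega=\Lambda_{2L}$. Replace $L$ by $L/4$ and use monotonicity in the domain, Lemma 3.2(i), to conclude. ∎

## 6. Bounds on the free energy: proof of Propositions 4.2–4.4

We use the Gärtner–Ellis theorem in the following form. Suppose that $\log\mathbf Ee^{-\theta X}=(\sigma\theta^2/2+o(1))\log L$ for $\theta$ in a neighborhood of $b_0/\sigma$. Then
$$\mathbf P(X\le-b_0\log L)\ge L^{-b_0^2/(2\sigma)-o(1)}.\tag{6.1}$$
When $\sigma=0$ we only use $b_0=0$, and we read $b_0^2/(2\sigma)$ as $0$. In that case (6.1) follows from the symmetry of $X$.

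### 6.1. Proof of Proposition 4.2

Let $\mathbf Q$ be $\mathbf P_{\Lambda_N}$ conditioned on $\ell_L(z)=0$ for all $z\in16L\mathbb Z^2$. The sums of $\phi$ over two consecutive such boxes differ by an integer variable of variance at most $CL^4$. The Shannon entropy of such a variable is at most $C\log L$. By Lemma 3.2(iii),
$$\mathrm{Ent}(\mathbf Q|\mathbf P_{\Lambda_N})\le CN^2L^{-2}\log L .$$
Let $A_n=\{\phi\le-n\}$. Then (3.1) and the entropy inequality give
$$F(u)\ge\liminf_N\frac{\mathbf Q\big[u|A_n|-c_2\mathcal N(A_n)\big]}{|\Lambda_N|}-\frac{C\log L}{L^2}.\tag{6.2}$$

The measure $\mathbf Q$ has the form $\mathbf P_U$. Every site is within distance $8L$ of the center of a box with zero average. Hence Corollary 3.6 bounds the exponential moments of $\phi(x)$, and of $(\phi(x)+\phi(y))/2$ for $x\sim y$, uniformly in the sites and in $N$. Letting $n\to\infty$ and then $L\to\infty$ in (6.2) gives $F\ge0$.

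Now take $n=\lceil b_*\log L\rceil$. Chernoff's bound gives, for $x\sim y$,
$$\mathbf Q(x,y\in A_n)\le L^{-I_{6\beta}(b_*)+o(1)}=L^{-2+o(1)}.$$

For a positive proportion of sites $x$, the box $x+\Lambda_L$ lies in $\Lambda_N$ and avoids all the constrained boxes. Functions supported in such a box satisfy the constraints. By Lemma 3.2(i) and Proposition 4.1, the upper bound on $\mathbf Q[e^{-\theta\phi(x)}]$ is then sharp for $|\theta|<4\beta$. So (6.1) holds for $X=\phi(x)$ and every $b_0<4\beta\sigma$.

Lowering $\phi(x)$ by $k$ preserves the constraints and costs at most a factor $e^{-4\beta k}$. Therefore
$$\mathbf Q(x\in A_n)\ge L^{-b_0^2/(2\sigma)-4\beta(b_*-b_0)-o(1)} .$$
As $b_0\uparrow4\beta\sigma$ the exponent tends to $-I$. If $\sigma=0$, it equals $-I$ at $b_0=0$. Insert the two estimates in (6.2). ∎

### 6.2. Proof of Proposition 4.3

We follow low regions through finitely many scales, as in the study of the Gaussian maximum in [BDG]. Let $s=N^{-2}\mathrm{Ent}(\nu|\mathbf P^\circ)$.

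**Lemma 6.1.** *Let $\mathcal E_1,\mathcal E_2$ depend on the field in $\Lambda_\rho$, with $\rho$ dyadic. Suppose that $\mathbf P^\psi_{\Lambda_\rho}(\mathcal E_2)\ge\lambda\,\mathbf P^\psi_{\Lambda_\rho}(\mathcal E_1)$ for all $\psi$, where $\lambda\le1$. Then*
$$\nu(\mathcal E_2)\ge\tfrac\lambda4\,\nu(\mathcal E_1)-C\rho^2s .$$

*Proof.* For such an event $\mathcal E$ let $\pi=\mathbf P^\phi_{\Lambda_\rho}(\mathcal E)$. Under the SOS measure in the box, both $e^{\mathbf 1_{\mathcal E}-2\pi}$ and $e^{\pi/2-\mathbf 1_{\mathcal E}}$ have mean at most one. Take $(N/4\rho)^2$ separated translates of the box that avoid the origin. Under $\mathbf P^\circ$ they are independent given the field outside them. The entropy inequality and translation invariance give
$$\nu(\mathcal E)\le2\nu[\pi]+16\rho^2s,\qquad\tfrac12\nu[\pi]\le\nu(\mathcal E)+16\rho^2s .$$
Apply the first bound to $\mathcal E_1$ and the second to $\mathcal E_2$. ∎

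Let $b_0=\min(b,6\beta\sigma)$ and $\alpha=b_0^2/(2\sigma)$. Then $\alpha+6\beta(b-b_0)=I_{6\beta}(b)<2$. Fix a large integer $K$, and then a small $\varepsilon$, such that
$$\frac2K+2K\varepsilon<\delta,\qquad\alpha':=\alpha+2K\varepsilon+6\beta\Big(b-b_0+\frac{b_0}K+2K\varepsilon\Big)<2.\tag{6.3}$$
For $0\le i<K$, let $r_i$ be the largest power of two not exceeding $r^{1-i/K}$. Set
$$t_i=\Big(b-\frac{ib_0}K+2i\varepsilon\Big)\log r,\qquad k_i=\lceil t_i+\varepsilon\log r\rceil,$$
$$p_i=\nu(\ell_{r_i}(0)\le t_i),\qquad\Delta_i=r^{-\delta-2i/K}.$$
By assumption, $r_i^2s\le\Delta_i$.

If $\ell_{r_i}(0)\le t_i$, then $\mathcal B_{r_i}(k_i)$ or $\Gamma_{r_i}$ occurs. By (5.5),
$$\nu(\mathcal B_{r_i}(k_i))\ge p_i-C\Delta_i .$$
Let $i\le K-2$. On $\mathcal B_{r_i}(k_i)$, apply the exploration principle, Proposition 4.1 and (6.1). They show that $\ell_{r_{i+1}}(0)\le t_{i+1}$ has conditional SOS probability at least $r^{-\alpha/K-\varepsilon}$. Lemma 6.1 yields
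$$p_{i+1}\ge\tfrac14r^{-\alpha/K-\varepsilon}p_i-C\Delta_i .$$
By induction, $p_i\ge10^{-3}r^{-i\alpha/K-2i\varepsilon}$. At each step the error $\Delta_i$ is negligible, because $\alpha<2$ and by the first condition in (6.3).

Finally let $k=k_{K-1}\ge0$. By symmetry and FKG, $\mathbf P_\Omega(\phi(0)\le0,\ \phi(e_1)\le0)\ge1/4$. Lowering both heights by $k$ affects six edges. On $\mathcal B_{r_{K-1}}(k)$, the event $\{0,e_1\}\subset A$ therefore has conditional SOS probability at least $\frac14e^{-6\beta k}$. One more application of Lemma 6.1 gives
$$\nu(\{0,e_1\}\subset A)\ge cr^{-\alpha'}-C\Delta_{K-1}\ge r^{-2}.\qquad∎$$

### 6.3. Proof of Proposition 4.4

Clearly $G(u)\le u$. Set $\phi=1$ on a grid of fixed large mesh, and use (3.1), (3.3) and $\bar H\ge c_1\mathcal N$. This gives $\liminf_NN^{-2}\log\tilde Z(u)\ge F(u)$, which is positive by Proposition 4.2.

Let $\tilde\mu$ be the probability with partition function $\tilde Z(u)$. It is translation invariant and reflection positive. By convexity and $\tilde Z(0)\le1$,
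$$N^{-2}\log\tilde Z(u)\le u\,\tilde\mu(\phi(0)\le0).\tag{6.4}$$

Fix $q\ge2$, $b\in(0,b_*)$, $\theta\in(0,4\beta)$ and a small $\delta>0$. We take $q$ so large that $p=q/(q-1)$ satisfies $p\theta<4\beta$. Define $L$ and $r$ by
$$\tfrac14<L^2G(qu)\le1,\qquad r\le L^{1-\delta}<2r .$$
Both tend to infinity as $u\downarrow0$. For large $N$ we have $\tilde Z(u)\ge1$ and $\log\tilde Z(qu)\le2N^2/L^2$. We apply Theorem C with the block $\Lambda_{16L}$, so that $m=(N/32L)^2$.

*Step 1: the surface is high.* Let $\mathcal E$ be the event that $\ell_r(y)\le b\log r$ for at least half of the sites $y\in\Lambda_L$. We claim that $\tilde\mu(\mathcal E)\le L^{-2}$.

Otherwise $\bigcap_t\vartheta_t\mathcal E$ has probability at least $L^{-2m}$. Let $\nu$ be $\tilde\mu$ conditioned on this event, and set $\Sigma=\mathrm{Ent}(\nu|\mathbf P^\circ)+c_1\nu[\mathcal N(A)]$. The formula for the density of $\nu$ and the entropy inequality give, respectively,
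$$\Sigma\le u\,\nu|A|+2m\log L,\qquad qu\,\nu|A|-\Sigma\le\log\tilde Z(qu).$$
As $q\ge2$, it follows that $\Sigma\le CN^2L^{-2}\log L$.

Average $\nu$ over translations. This does not increase $\Sigma$, because the weights of $\mathbf P^\circ$ are translation invariant on $\{\|\phi\|_\infty\le M\}$. The averaged measure gives probability at least $1/512$ to $\{\ell_r(0)\le b\log r\}$. Since $L^{-2}\log L=o(r^{-2-\delta})$, it satisfies the hypotheses of Proposition 4.3 and violates its conclusion. This proves the claim.

*Step 2: contacts are rare.* For $y\in\Lambda_L$ let $f=e^{\theta(\ell_r(y)-\phi(0))}$. Theorem C and Hölder's inequality give
$$\tilde\mu[f]\le\mathbf E_{\mathbb T}\Big[\prod_t\vartheta_tf^p\Big]^{1/(pm)}\Big(\frac{\tilde Z(qu)^{1/q}}{\tilde Z(u)}\Big)^{1/m}.$$
The last factor is bounded. Apply Lemma 3.5 to $\phi(0)-\ell_L(0)$ and to $\ell_r(y)-\ell_L(0)$. We get $\ell_r(y)-\phi(0)=\langle j,\eta\rangle$, where $j$ is supported in $\Lambda_{11L}$ and
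$$\|j\|_2^2\le\frac{(1+\sqrt\delta)^2+o(1)}{2\pi}\log L,\qquad\mathcal R(j)\le C,\qquad p\theta\|j\|_\infty\le\beta'<\beta .$$
The reflected copies of $j$ have separated supports. Lemma 3.4 therefore gives $\tilde\mu[f]\le L^{p\sigma\theta^2(1+\sqrt\delta)^2/2+o(1)}$.

If $\phi(0)\le0$ and $\mathcal E$ fails, then $\ell_r(y)-\phi(0)>b\log r$ for half of the sites $y$. By Markov's inequality,
$$\tilde\mu(\phi(0)\le0)\le L^{-2}+L^{-\theta b(1-\delta)+p\sigma\theta^2(1+\sqrt\delta)^2/2+o(1)}.$$
The second exponent tends to $-I$ as $(b,\theta,\delta,p)\to(b_*,4\beta,0,1)$. Since $I<2$ and $L^{-2}\asymp G(qu)$, the result follows from (6.4). ∎

## 7. Layering in the smooth phase: proof of Theorem 2.4

In this section $\beta>\beta_R$, so $\sigma=0$. We first prove a Peierls estimate on a large scale $R$, uniformly in the level. We then use it to force a jump, in the spirit of [KS].

### 7.1. Long level lines are rare

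Triangulate $\mathbb Z^2$ by adding the diagonals $\{x,x+(1,1)\}$. The *level lines at level $n$* are the curves of the dual hexagonal lattice that separate $\{\phi\ge n\}$ from $\{\phi<n\}$. Let $\mathcal L_n$ be the event that an arc of such a line, contained in $\Lambda_{3R}$, joins two plaquettes at distance at least $R/3$.

**Lemma 7.1.** *Let $R$, and then $N$, be large. For the block $\Lambda_{4R}$, all $n\ge1$ and all $h\in[h_0,h_0+R^{-2}]$, we have $z_{\mu_h}(\mathcal L_n)\le1/R$.*

The proof trades each arc for a pair of dislocations. Such a comparison is made for the discrete Gaussian model in [AHPS].

*Proof.* There are $m=(N/8R)^2$ blocks, and each carries the reflected triangulation. The event $\mathcal L_n$ depends only on $\max(\phi,0)$. By Lemma 3.1, (3.3) and $F\ge0$,
$$z_{\mu_h}(\mathcal L_n)^m\le C^m\,\frac{W}{\mathcal Z_{\mathbb T}},\qquad W=\sum_{\phi\in\mathbb Z^{\mathbb T}}e^{-\beta\mathcal H(\phi)}\prod_t\vartheta_t\mathbf 1_{\mathcal L_n}.\tag{7.1}$$
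The sum $W$ does not depend on $n$, and we take $n=1$.

In each block $t$ choose an arc that joins two plaquettes $p_t,q_t$ at distance at least $R/3$ and does not otherwise visit them. Let $e_t$ be the side of $p_t$ that it crosses, with its higher end marked. There are at most $(CR^4)^m$ choices of $(p_t,q_t,e_t)_t$, and we fix one. For a family $\gamma$ of arcs with these data, let $\gamma^+$ and $\gamma^-$ be the sets of higher and lower ends of the crossed edges, diagonals included.

*Step 1: lowering one side.* For $k\in\{0,1\}$, define $\mathcal H_k$ by modifying $\mathcal H$ as follows. On each crossed edge $\{x,y\}$ of the square lattice, with $x\in\gamma^+$, replace $|\phi(x)-\phi(y)|$ by $|\phi(x)-k|+|\phi(y)|+1$. Let
$$W_k(\gamma)=\sum_\phi e^{-\beta\mathcal H_k(\phi)}\,\mathbf 1\{\phi\ge k\text{ on }\gamma^+,\ \phi\le0\text{ on }\gamma^-\}.$$
The contribution of $\gamma$ to $W$ is at most $W_1(\gamma)$.

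Up to a constant, $\mathcal H_k$ is the SOS energy of the torus cut along $\gamma$, with boundary values $k$ and $0$ on the two sides of the cuts. Without the indicator, the sum is no larger for $k=1$ than for $k=0$, by Lemma 3.2(iii). The probability of the indicator is also no larger for $k=1$, by the coupling (3.2). Hence $W_1(\gamma)\le W_0(\gamma)$.

*Step 2: forgetting the arcs.* For $\phi$ counted in $W_0(\gamma)$, let $\eta=\nabla\phi+\sum_t\chi_t$. Here $\chi_t$ adds one unit to the drop from $\gamma^+$ to $\gamma^-$ on the edges crossed by the $t$-th arc. Then $\|\eta\|_1=\mathcal H_0(\phi)$.

We claim that $\eta$ comes from at most $\prod_t|\eta(e_t)|$ pairs $(\gamma,\phi)$. There are at most $|\eta(e_t)|$ possibilities for the values of $\phi$ at the ends of $e_t$. Let $\phi'=\phi+\mathbf 1_{\gamma^+}$. On the two square lattice edges of any triangle visited by an arc, $\eta=\nabla\phi'$. So when the arc enters a triangle, $\eta$ determines $\phi'$ at the third vertex. That vertex is in $\gamma^+$ if $\phi'\ge1$ there, and in $\gamma^-$ otherwise. This determines the next step. We thus recover the arcs, and then $\phi$, which proves the claim.

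Fix one reference family $(\chi^0_t)$. Each difference $\chi_t-\chi^0_t$ has zero circulation and is supported inside a block, so it is a gradient. Let $U$ be spanned by the gradients and the $\chi_t^0$. For $\eta\in U$, let $Y_t$ be the coefficient of $\chi^0_t$. Up to a sign, $Y_t$ is the circulation of $\eta$ around $p_t$. We have shown that
$$\frac1{\mathcal Z_{\mathbb T}}\sum_\gamma W_0(\gamma)\le\frac{\mathbf E_U\big[\prod_t|\eta(e_t)|;\ Y\equiv1\big]}{\mathbf P_U(Y\equiv0)}\le C^m\,\mathbf P_U(Y\equiv1)^{1/2}.\tag{7.2}$$
In the last inequality, the numerator is bounded by Cauchy–Schwarz and Lemma 3.2(i). The denominator is at least $C^{-m}$ by Lemma 3.2(iii), because each $Y_t$ has bounded variance.

*Step 3: dislocations are expensive.* On plaquettes, set
$$g_t(p)=12\,\Big(\log\frac{R}{8\max(|p-p_t|,K)}\Big)_+ ,$$
where $K$ is a large constant. This function vanishes at $q_t$. Sum $g_t(p)$ times the circulation around $p$, and sum by parts. We get $12\log(R/8K)\,Y_t=\langle j_t,\eta\rangle$ on $U$, where $j_t(e)$ is, up to a sign, the increment of $g_t$ across $e$.

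For large $K$ we have $\|j_t\|_\infty\le\beta/2$. Moreover $\|j_t\|_2^2\le C\log R$ and $\mathcal R(j_t)\le C$. Since $\sigma=0$, Lemma 3.4 gives $\Psi_U(\sum_tj_t)\le m\cdot o(\log R)$. Hence $\mathbf P_U(Y\equiv1)\le R^{(-12+o(1))m}$.

By (7.1) and (7.2), $z_{\mu_h}(\mathcal L_n)\le R^{4-6+o(1)}$. ∎

For $x\in R\mathbb Z^2$, let $\mathcal G_x$ be the event that $\{\phi\ge n\}$ crosses $x+[0,R]^2$ from left to right in the triangulation. If it fails, then $\{\phi<n\}$ crosses this square from top to bottom.

Suppose that exactly one of $\mathcal G_x,\mathcal G_{x'}$ occurs, for neighbors $x,x'$ of $R\mathbb Z^2$. In the periodic lift to the plane, some level line separates the two crossings. It meets $x+\Lambda_{2R}$ and has diameter at least $R$. Hence the translate of $\mathcal L_n$ by $x$ occurs.

Any $k$ points of $R\mathbb Z^2$ include $k/256$ that are congruent modulo $16R$. By Theorem C and Lemma 7.1, the corresponding $k$ translates of $\mathcal L_n$ all occur with probability at most $R^{-k/256}$. Now sum over the contours in $R\mathbb Z^2$ that surround $x$, surround $y$, or wind around the torus. For large $R$ and $N$ this gives
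$$\mu_h(\mathcal G_x\,\triangle\,\mathcal G_y)\le\frac1{100}\qquad\text{for all }x,y,\ n\ge1,\ h\in[h_0,h_0+R^{-2}].\tag{7.3}$$
We fix such an $R$.

### 7.2. The contact fraction must jump

Let $h_1\in(h_0,h_0+R^{-2}]$. It suffices to show that $\mathrm f(\beta,\cdot)$ is not differentiable everywhere on $(h_0,h_1]$. Suppose that it is, and call its derivative $\rho(h)$. By Theorems 2.2 and 2.3, $\rho(h)>0$ and $\rho(h)\to0$ as $h\downarrow h_0$.

We use two facts. First, if $h_N\to h\in(h_0,h_1]$, then the contact fraction under $\mu_{h_N}$ tends to $\rho(h)$ in probability. This follows from (3.3) and convexity. Second, $\mu_h[e^{\beta\mathcal H/2}]\le C^{N^2}$, so that
$$\mu_h|\nabla\phi(e)|\le C.\tag{7.4}$$

*Step 1: choice of the level.* By monotonicity, $\mathbf P^{0,h_1}_\Lambda(\phi(0)=0)$ decreases with $\Lambda$. Its limit is a lower bound for the contact fraction in every box, so it is at most $\rho(h_1)$. Choose $L$ such that this probability is at most $1.1\rho(h_1)$ for $\Lambda=\Lambda_L$. Fix $x\notin\Lambda_L$. Conditioning on the field outside $\Lambda_L$ gives, as $N\to\infty$,
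$$\rho(h_1)-o(1)\le1.1\,\rho(h_1)\,\mu_{h_1}(\phi(x)\le k)+\mu_{h_1}(|\phi(x)-\phi(0)|>k).$$
By (7.4), $\mu_{h_1}(\phi(x)\le k)\ge0.8$ for a large fixed $k$. Using (7.4) again, we can fix $n$ such that $\mu_{h_1}(\mathcal G_0)<1/2$ for all large $N$.

*Step 2: choice of the reward.* Moving $\phi(0)$ to $0$ shows that $\mu_h(\phi(0)<n)\le ne^{4\beta n}\mu_h(\phi(0)=0)$. Since $\rho(h_0+)=0$, there is $h_2\in(h_0,h_1)$ such that $\mu_{h_2}(\mathcal G_0)>1/2$ for all large $N$. By continuity, $\mu_{h_N}(\mathcal G_0)=1/2$ for some $h_N\in[h_2,h_1]$. We pass to a subsequence along which $h_N$ converges, and write $\mu=\mu_{h_N}$.

*Step 3: two ordered phases.* Let $Y$ be the proportion of $x\in R\mathbb Z^2\cap\mathbb T$ for which $\mathcal G_x$ occurs, and let $\mathcal M=\{Y>1/2\}$. By (7.3),
$$\mu|Y-\mathbf 1_{\mathcal M}|\le2\mu[Y(1-Y)]\le\tfrac1{100}.$$
So $\mu(\mathcal M)\in[0.49,0.51]$. The event $\mathcal M$ is increasing. By FKG we can couple $\phi\sim\mu(\cdot\mid\mathcal M^c)$ and $\phi'\sim\mu(\cdot\mid\mathcal M)$ so that $\phi\le\phi'$.

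On average, at least $9/10$ of the squares $x+[0,R]^2$ contain a site $y$ with $\phi(y)<n\le\phi'(y)$. By (7.4), the expected number of such sites for which also $\phi\le C$ within distance $2$ of $y$ is at least $cN^2$. Here $c$ and $C$ depend on $n$ and $R$.

*Step 4: their contact fractions differ.* As in [L2, Section 8], consider the conditional probability of a contact at $x$ given the other heights:
$$g_x(\phi)=e^{h_N}\Big(e^{h_N}+\sum_{k=1}^M\exp\Big[\beta\sum_{y\sim x}\big(2\min(\phi(y),k)-k\big)\Big]\Big)^{-1}.$$
It is nonincreasing in $\phi$. If $x$ neighbors one of the sites found in Step 3, the term $k=n$ shows that $g_x(\phi)-g_x(\phi')\ge c$. Thus
$$\mathbf E\sum_x\big(g_x(\phi)-g_x(\phi')\big)\ge cN^2 .$$

Under $\mu$, the variables $\mathbf 1_{\{\phi(x)=0\}}-g_x$ are centered, and they are orthogonal at distinct non-adjacent sites. Their sum therefore has expectation $O(N)$ under both conditioned measures. It follows that the mean contact fractions given $\mathcal M$ and given $\mathcal M^c$ differ by at least $c/2$. This contradicts the convergence in probability of the contact fraction, and proves Theorem 2.4. ∎

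## Appendix A. Correlation inequalities and flows

### A.1. Proof of Lemma 3.2

**Theorem D** ([RS, Theorem 2.1]). *Let $\mathcal L$ be a lattice in a Euclidean space, and let $\varrho(B)=\sum_{x\in B}e^{-|x|^2/2}$. For all $x,y$,*
$$\varrho(\mathcal L+x)^2\varrho(\mathcal L+y)^2\le\varrho(\mathcal L)^2\varrho(\mathcal L+x+y)\,\varrho(\mathcal L+x-y).$$

Let $\Phi$ be the log-Laplace transform of a centered Gaussian measure on a lattice. After completing squares, Theorem D reads
$$\Phi(j+w)+\Phi(j-w)\ge2\Phi(j)+2\Phi(w).$$
Taking $w=j$ and iterating gives
$$\Phi(j)\ge\lim_n4^n\Phi(2^{-n}j)=\tfrac12\mathrm{Var}\langle j,\eta\rangle.\tag{A.1}$$
Letting $w\to0$ shows that an exponential tilt can only increase variances, and hence second moments. Therefore
$$\mathrm{Cov}\big(\cosh\langle j,\eta\rangle,\langle w,\eta\rangle^2\big)\ge0,\qquad\mathrm{Cov}\big(\langle j,\eta\rangle^2,\langle w,\eta\rangle^2\big)\ge0.\tag{A.2}$$
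Poisson summation gives $\varrho(\mathcal L+x)\le\varrho(\mathcal L)$. It follows that $\Phi$, and so the covariance, is dominated by that of the continuous Gaussian on the span of $\mathcal L$.

We pass to SOS through the identity
$$e^{-\beta|\eta|}=\frac\beta{\sqrt{2\pi}}\int_0^\infty s^{-1/2}e^{-\eta^2/(2s)-\beta^2s/2}\,ds.\tag{A.3}$$
It introduces variables $(s_e)_{e\in E}$, given which $\eta$ is a lattice Gaussian. Part (ii) follows from (A.1) and Jensen's inequality. The first claim of (iii) follows by integrating $\varrho(\mathcal L+x)\le\varrho(\mathcal L)$. It shows that $0$ is the most likely value of $Y$, which gives the second claim.

For (i), we may assume $U=U'\cap w^\perp$. Reweight $\mathbf P_{U'}$ by $e^{-t\langle w,\eta\rangle^2}$. Given $s$, the field is still a lattice Gaussian. In the variables $1/s_e$, the mixed second derivatives of the log-density of $s$ are $\frac14\mathrm{Cov}(\eta_e^2,\eta_f^2\mid s)$. These are nonnegative by (A.2), so $s$ satisfies the FKG inequality.

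By (A.2), the conditional means of $\cosh\langle j,\eta\rangle$ and of $\langle w,\eta\rangle^2$ increase with $s$, and their conditional covariance is nonnegative. Their total covariance is therefore nonnegative. Hence the Laplace transform decreases with $t$. Letting $t\to\infty$ proves $\Psi_U\le\Psi_{U'}$. The remaining bounds in (i) follow by taking $U'=\mathbb R^E$.

The same argument shows that $\langle j,\eta\rangle^2$ is negatively correlated with $e^{-t\eta_e^2}$. Since $|\eta_e|=c\int_0^\infty(1-e^{-t\eta_e^2})t^{-3/2}dt$, variances decrease with $\beta$.

For (iv), differentiating (A.3) gives
$$\mathbf E[s_e\mid\eta]=\beta^{-2}(1+\beta|\eta_e|),\qquad\mathbf E[\eta_e^2/s_e\mid\eta]=\beta|\eta_e| .$$
Domination by the continuous Gaussian gives $\mathbf E[\sum_e\eta_e^2/s_e\mid s]\le\dim U$ and $\mathrm{Var}(\langle j,\eta\rangle\mid s)\le\sum_es_ej_e^2$. The sum of the two variances in (iv) is thus at most
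$$\sum_e\mathbf Es_e=\beta^{-2}\Big(|E|+\sum_e\mathbf E[\eta_e^2/s_e]\Big)\le\beta^{-2}(|E|+\dim U).\qquad∎$$

### A.2. Proof of Lemma 3.5

Up to a sign, an identity $\langle p-q,\phi\rangle=\langle j,\nabla\phi\rangle$ says that $j$ is a flow carrying the probability $p$ to the probability $q$.

*Flows on one scale.* Let $p,q$ be supported in a box of side $Cr$. Suppose that $p$ gives mass at most $C/r$ to each row, and $q$ gives mass at most $C/r$ to each column. Move $p$ along rows to the product of its vertical marginal with the horizontal marginal of $q$. Then move along columns to $q$. This flow has $\|j\|_\infty\le C/r$, and hence $\|j\|_2^2+\mathcal R(j)\le C$.

*The case $X=\ell_r(0)$.* We may assume $L\ge2r$. Let $\chi$ be smooth and nondecreasing, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Let $j(e)$ be the flux, through the edge dual to $e$, of the vector field
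$$\chi(|z|/r)\,\big(1-\chi(|z|/L)\big)\,\frac z{2\pi|z|^2}.$$
This flow carries a probability of size $O(r^{-2})$ on $\Lambda_r$ to one of size $O(L^{-2})$ on $\Lambda_L$. We have $|j(e)|\le C/(r+|e|)$, and the increments of $j$ are at most $C/(r+|e|)^2$. Hence $\|j\|_2^2=\frac1{2\pi}\log(L/r)+O(1)$ and $\mathcal R(j)\le C$. Adding a one-scale flow at each end turns the two probabilities into the required box averages. This changes both quantities by $O(1)$.

*The other two cases.* Fix a large $K$. For $X=\phi(0)$, send mass $1/4$ along each of the four half-axes. For the pair, send mass $1/6$ along each of the six half-lines that start with an edge leaving the pair. Deposit the mass uniformly between distances $K$ and $2K$.

Carry each of these segments to the uniform law on $\Lambda_K$ by a one-scale flow, exchanging rows and columns for the horizontal segments. Then use the previous case with $r=K$. The resulting flow has supremum at most $\frac14+C/K$ for the single site and $\frac16+C/K$ for the pair. The other bounds change only by constants depending on $K$. ∎
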